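\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newenvironment{pf}{\par\medskip\noindent{\em Proof. }}{\hfill $\square$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\em Proof of #1. }}{\hfill $\square$\par\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Stab}{\mathrm{Stab}}

\title{Virtually special hyperbolic groups have common virtually special quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any two non-elementary virtually special hyperbolic
groups have a common quotient of the same kind, answering a question
of Caprace. More generally, every non-elementary subgroup that
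normalizes no non-trivial finite subgroup surjects onto such a
quotient. It follows that there is a sofic torsion-free Tarski monster.
\end{abstract}

A group is \emph{virtually special} if a subgroup of finite index is
the fundamental group of a compact special cube complex, in the sense
of Haglund and Wise \cite{HW}. By Agol's theorem \cite{Ag}, this holds
for every hyperbolic group that acts geometrically on a CAT(0) cube
complex. Examples include the fundamental groups of closed hyperbolic
3-manifolds, hyperbolic Coxeter groups and finitely presented $C'(1/6)$
groups. All of these are linear over $\Z$, and their quasiconvex
subgroups are separable.

Olshanskii \cite{Ol93} proved that any two non-elementary hyperbolic
groups have a common non-elementary hyperbolic quotient. His method,
extended by Osin \cite{Os10} and Hull \cite{Hu}, gives no control over
finite quotients, and according to the recent preprint \cite{OAI}
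hyperbolic groups need not be residually finite. Caprace asked whether
common quotients can be found among virtually special groups
\cite[Problem 5.19(ii)]{Ca}. We show that they can.

\begin{thm}[Corollary \ref{Common}]
Any finite collection of non-elementary virtually special hyperbolic
groups has a common quotient that is non-elementary, virtually special
and hyperbolic.
\end{thm}

Behind Olshanskii's theorem is a more flexible statement, which forces
a given subgroup to map onto the quotient. This too has a virtually
special version.

\begin{thm}[Theorem \ref{Main}]
Let $H$ be a non-elementary subgroup of a virtually special hyperbolic
group $G$, and suppose that $H$ normalizes no non-trivial finite
subgroup. Then $G$ has a non-elementary virtually special hyperbolic
quotient onto which $H$ surjects.
\end{thm}

A \emph{torsion-free Tarski monster} is a non-abelian simple group whose
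proper non-trivial subgroups are all infinite cyclic. The first
examples are due to Olshanskii \cite{Ol79}. We know of none that has
previously been shown to be sofic.

\begin{thm}[Corollary \ref{Monster}]
There is a torsion-free Tarski monster that is locally embeddable into
finite groups, and is therefore sofic.
\end{thm}

Several ways of producing cubulated quotients are known. Wise's
Malnormal Special Quotient Theorem \cite{Wi} kills sufficiently deep
finite-index subgroups of malnormal quasiconvex subgroups. Martin and
Steenbock \cite{MS} treat small cancellation over free products, and
Futer and Wise \cite{FW} treat random quotients, using a criterion on
which we rely. The closest work is the cubical Rips construction of
Arenas \cite{Ar}. She uses relators that are long words in a malnormal
free subgroup transverse to the hyperplanes, and we do the same in
section \ref{Relators}. For torsion-free groups, her method comes close
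to giving common quotients.

Two obstacles remain in general. The subgroup $H$ may preserve a
hyperplane, and then no long word in $H$ satisfies a cubical small
cancellation condition. Also, the criterion of \cite{FW} applies only
to torsion-free groups. We overcome both with the methods by which
Wilton \cite{Wil07} proved that elementarily free groups are subgroup
separable. He passes to a cover in which every elevation of a curve is
homologically non-trivial, and then controls all the elevations at once
using homology modulo $M$. We use this device to change the cubulation,
so that prescribed elements preserve no hyperplane. He then completes
pre-covers to covers by matching their hanging elevations, calling this
Stallings' Principle after \cite{St}. We use the freedom in the matching
to find a torsion-free subgroup of finite index that can hold the
relators.

Section \ref{Background} collects the results that we quote. In section
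\ref{Transverse} we construct the new cubulation, and in section
\ref{Relators} we use it to find a quotient in which $H$ has finite
index. For torsion-free groups, this already proves the main theorem.
Section \ref{Regluing} deals with torsion, and section \ref{End}
contains the main theorem and its consequences.

Our arguments do not bound the dimension of the cube complexes
involved, and they say nothing about Tarski monsters of finite exponent.

\section{Virtually special hyperbolic groups}\label{Background}

A subgroup of a hyperbolic group $G$ is \emph{non-elementary} if it is
not virtually cyclic. If $G$ is non-elementary, its \emph{finite
radical} is its largest finite normal subgroup, and consists of the
elements with finite conjugacy class. An element $g$ of infinite order
has fixed points $g^\pm\in\partial G$ and lies in a unique maximal
virtually cyclic subgroup $E(g)$. Two such elements are
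\emph{commensurable} if they have conjugate non-zero powers.

A family $\cP$ of subgroups is \emph{almost malnormal} if, for
$P,P'\in\cP$, the intersection $P\cap gP'g^{-1}$ is finite unless $P=P'$
and $g\in P$. If $\cP$ is a finite almost malnormal family of
quasiconvex subgroups, then $G$ is hyperbolic relative to $\cP$
\cite{Bo}. Moreover, distinct left cosets of members of $\cP$ have
\emph{bounded overlap}: the intersection of their
$\epsilon$-neighbourhoods has diameter bounded in terms of $\epsilon$.

We use the following standard facts freely (see \cite{CDP}).
Quasi-geodesics are stable and satisfy a local-to-global principle. A
quasiconvex subgroup of infinite index has nowhere dense limit set. If
$G$ is non-elementary, the pairs $(g^+,g^-)$, with $g$ in a given
infinite normal subgroup, are dense in $\partial G\times\partial G$.

The vertices of a CAT(0) cube complex carry the combinatorial metric,
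and half-spaces are regarded as sets of vertices. A hyperplane
\emph{meets} a set of vertices if the set contains an end-point of a
dual edge. After subdividing, a geometric action has no inversions, and
then every element of infinite order has a combinatorial axis
\cite{Ha23}. Hyperplane stabilizers in a hyperbolic group are
quasiconvex.

\begin{thm}[\cite{Ag}, \cite{HW}, \cite{Mi}]\label{Special}
Let $G$ be hyperbolic. If a finite-index subgroup acts geometrically on
a CAT(0) cube complex, then $G$ is virtually special. If $G$ is
virtually special, then quasiconvex subgroups, and products of two
quasiconvex subgroups, are closed in the profinite topology.
\end{thm}

\begin{thm}[Bergeron--Wise \cite{BW}]\label{Boundary}
Let $G$ be hyperbolic. Suppose that for all distinct
$\xi,\eta\in\partial G$ there is a quasiconvex subgroup $L$ such that
the complement of its limit set is a disjoint union of two
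$L$-invariant open sets, one containing $\xi$ and the other $\eta$.
Then $G$ acts geometrically on a CAT(0) cube complex in which every
hyperplane stabilizer is commensurable with a conjugate of one of these
subgroups $L$.
\end{thm}

\begin{thm}[\cite{Os07}; see also \cite{GM}]\label{Filling}
Let $G$ be hyperbolic relative to $\cP\cup\{J\}$ and let $B\subset G$ be
finite. If $N\lhd J$ avoids a certain finite subset of
$J\smallsetminus1$, then $B$, $J/N$ and the members of $\cP$ inject into
$\bar G=G/\langle\!\langle N\rangle\!\rangle$, and $\bar G$ is hyperbolic
relative to $\cP\cup\{J/N\}$. If $G$ and $J/N$ are torsion-free, then so
is $\bar G$.
\end{thm}

The last assertion holds because elements that are elliptic on the
relative Cayley graph lift to elliptic elements
\cite[Theorem 7.19]{DGO}.

Let $X$ be a compact non-positively curved cube complex, and let
$Y_1,\ldots,Y_k\to X$ be local isometries of compact connected
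complexes. Write $\|Y_i\|$ for the systole of $Y_i$. A \emph{piece} of
$Y_i$ is the intersection of an elevation
$\tilde Y_i\subset\tilde X$ either with another elevation of some
$Y_j$, or with the carrier of a hyperplane disjoint from $\tilde Y_i$.

\begin{thm}[Futer--Wise {\cite[Theorem 3.5]{FW}}]\label{Cubulation}
Suppose that each $Y_i$ deformation retracts to a closed geodesic, and
that its pieces have diameter less than $\|Y_i\|/20$. Suppose also that
every hyperplane of $Y_i$ has contractible complement, and has an
embedded carrier of diameter less than $\|Y_i\|/20$. Then
$\pi_1X/\langle\!\langle\pi_1Y_1,\ldots,\pi_1Y_k\rangle\!\rangle$ acts
geometrically on a CAT(0) cube complex.
\end{thm}

In our application the ratios of these diameters to the systoles tend
to zero, so it is immaterial whether they are measured in the
combinatorial or the CAT(0) metric.

\begin{defn}
Let $\cP$ be a finite, possibly empty, almost malnormal family of
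quasiconvex subgroups of a hyperbolic group. A subgroup is
\emph{suitable} if it is non-elementary, is not conjugate into a member
of $\cP$, and normalizes no non-trivial finite subgroup.
\end{defn}

\begin{lem}\label{Suitable}
Let $H$ be suitable. Every finite-index normal subgroup of $H$ is
suitable. Furthermore, $H$ contains arbitrarily many pairwise
non-commensurable elements $f$ of infinite order, not conjugate into
members of $\cP$, with $E(f)=\langle f\rangle$.
\end{lem}
\begin{pf}
A finite-index normal subgroup $H'$ normalizes a unique maximal finite
subgroup \cite{Ol93}. This is normalized by $H$, so is trivial. If $H'$
lies in a conjugate of a member of $\cP$, then so does $H$, by almost
malnormality. The second assertion is \cite[Lemma 5.6]{Hu}, applied to
the relative Cayley graph.
\end{pf}

\section{Transverse cubulations}\label{Transverse}

This section is devoted to the following theorem. Fioravanti and Hagen
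\cite{FH} have shown how to add a bent hyperplane to a cubulation. Here
we have to replace all the hyperplanes.

\begin{thm}\label{Recubulate}
Let $G$ be a non-elementary virtually special hyperbolic group, and let
$h_1,\ldots,h_m\in G$ have infinite order. Then $G$ acts geometrically
on a CAT(0) cube complex in which no non-trivial power of any $h_i$
preserves a hyperplane.
\end{thm}

Let $G_0$ be a finite-index subgroup that is the fundamental group of a
compact special cube complex with two-sided hyperplanes, and let $E$ be
the universal cover. The hyperplanes of $E$ have a $G_0$-invariant
co-orientation, and none crosses a translate of itself. Fix a vertex
$p$. Let $\cC$ be a finite union of non-trivial conjugacy classes of
$G_0$ that contains a power of every $G$-conjugate of every $h_i$.

The plan is to cut every elevation of every curve in $\cC$, using a
family of hyperplanes so sparse that the complementary regions separate
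the boundary.

\subsection{Homology of elevations}

Let $G_1\lhd G_0$ have finite index. Call the $G_1$-orbits of
hyperplanes \emph{colours}, and number them $1,\ldots,b$. Let $f_j(x)$
be the signed number of hyperplanes of colour $j$ crossed by a path from
$p$ to the vertex $x$. Then $\phi_j(g)=f_j(gp)$ defines a homomorphism
$G_1\to\Z$, the intersection number with a hyperplane of
$G_1\backslash E$.

\begin{lem}\label{Homology}
The subgroup $G_1$ can be chosen so that, for every $h\in\cC$, some
$\phi_j$ is non-zero on $\langle h\rangle\cap G_1$.
\end{lem}
\begin{pf}
Conjugation by $G_0$ permutes the colours, so it is enough to treat one
$h$ from each class. Choose an axis for $h$ and a hyperplane $W$ that
crosses it. The translates of $W$ that cross the axis form finitely many
$\langle h\rangle$-orbits, represented by $W,g_1W,\ldots,g_nW$, and no
$g_i$ lies in $\langle h\rangle\Stab(W)$. By theorem \ref{Special} we can
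choose $G_1$, for all these $h$ at once, so that no $g_i$ lies in
$\langle h\rangle G_1\Stab(W)$. Every hyperplane of the colour of $W$
that crosses the axis is then of the form $h^kW$. These are all crossed
in the same direction, so the intersection number is non-zero.
\end{pf}

Fix such a $G_1$, and with it the number $b$. If $V$ has colour $j$,
then $f_j$ is constant on the negative side of the carrier of $V$,
because hyperplanes of one colour do not cross. Call this value the
\emph{level} $\ell(V)$. We have $\ell(gV)=\ell(V)+\phi_j(g)$ for
$g\in G_1$. If $V$ meets the ball $B(x,R)$, then
\begin{equation}\label{Level}
|\ell(V)-f_j(x)|\leq R+1.
\end{equation}

\subsection{Sparse families of hyperplanes}

The point of the next lemma is that $b$ does not depend on $R$.

\begin{lem}\label{Sparse}
Let $R\geq1$ and let $W$ be a hyperplane that meets $B(p,R)$. There are
a finite-index subgroup $K\subset G_0$ and a $K$-invariant set $\cV$ of
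hyperplanes such that:
\begin{enumerate}
\item at most $b$ members of $\cV$ meet any ball of radius $R$;
\item $W\in\cV$, and no other member meets $B(p,R)$;
\item for all $h\in\cC$ and $k\geq1$, some member of $\cV$ separates $p$
from a point of $\langle h^k\rangle p$.
\end{enumerate}
\end{lem}
\begin{pf}
Hyperplane stabilizers are separable, so there is a finite-index
subgroup $G_2\subset G_1$ such that no ball of radius $R$ meets two
hyperplanes from one $G_2$-orbit. List the orbits as $O_0,\ldots,O_N$,
with $W\in O_0$. As $h$ ranges over $\cC$, the generators $g$ of
$\langle h\rangle\cap G_2$ lie in finitely many $G_2$-conjugacy classes.
Choose a prime $M>10R(N+1)$ that exceeds all the numbers $|\phi_j(g)|$.
Put $c_0=\ell(W)$ and $c_i=10Ri$ for $i\geq1$, and set
$$
\cV=\bigcup_{i=0}^N\{V\in O_i\mid\ell(V)\equiv c_i \bmod M\}.
$$
This is invariant under the subgroup $K\subset G_2$ on which every
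$\phi_j$ vanishes modulo $M$.

By (\ref{Level}) we have $|c_0|\leq R+1$, so the $c_i$ are more than
$2R+2$ apart modulo $M$. Two members of the same colour that meet one
ball of radius $R$ therefore lie in the same $O_i$, and so coincide. This
proves 1. A member that meets $B(p,R)$ has $|\ell|\leq R+1$, so it lies
in $O_0$. This proves 2.

For 3, let $g$ generate $\langle h\rangle\cap G_2$, and choose $j$ with
$e=\phi_j(g)\neq0$. Take a path from $p$ to $gp$, and concatenate its
translates by $g^a$ for $0\leq a<kM$. A crossing of the first path with a
hyperplane $V$ of colour $j$ gives crossings, of the same sign, with the
hyperplanes $g^aV$. These lie in one $O_i$ and have levels $\ell(V)+ae$.
Since $e$ is invertible modulo $M$, we have $g^aV\in\cV$ for exactly $k$
values of $a$. The signed number of crossings with members of $\cV$ of
colour $j$ is thus $ke\neq0$, and some member separates $p$ from
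$g^{kM}p$.
\end{pf}

\subsection{Chains of half-spaces}

Choose $\delta\geq1$ so that Gromov products of vertices satisfy
$$
(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta,
$$
and put $D=2b\delta$. Let $\cV$ satisfy condition 1 of lemma
\ref{Sparse} with $R\geq4D$. Fix a vertex $o$, and consider the
half-spaces that are bounded by members of $\cV$ and do not contain $o$.
The \emph{depth} of one of them is its distance from $o$. A \emph{chain}
is a finite sequence of them in which consecutive terms intersect. The
next lemma is a deterministic relative of the renormalization arguments
used in fractal percolation \cite{CCD}.

\begin{lem}\label{Chains}
Suppose that $x$ and $y$ lie in the first and last terms of a chain, all
of whose terms have depth at least $r$. Then $(x|y)_o\geq r-D$.
\end{lem}
\begin{pf}
If $x$ and $y$ lie in a single half-space of depth at least $r$, then so
does the median of $o,x,y$, and hence $(x|y)_o\geq r$.

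We now induct on the length of the chain. We may assume that its terms
are distinct and that $r$ is their least depth. Call a term
\emph{shallow} if its depth is less than $r+D$. Divide the chain into
\emph{steps}, each of which is a shallow term or a maximal run of other
terms. By induction and the first paragraph, a point in the first term
of a step and a point in its last term have Gromov product at least
$r$. Points joined by at most $2b+1$ consecutive steps therefore have
product at least $r-2b\delta=r-D$. If there are at most $b$ shallow
terms, this finishes the proof.

Otherwise, let $z_0,\ldots,z_b$ be the points nearest to $o$ in the first
$b+1$ shallow terms. Then $(z_0|z_i)_o\geq r-D$, so
$$
d(z_0,z_i)\leq2(r+D)-2(r-D)=4D.
$$
Thus $b+1$ members of $\cV$ meet $B(z_0,R)$, which is impossible.
\end{pf}

\begin{pfof}{theorem \ref{Recubulate}}
Let $\xi,\eta\in\partial E=\partial G$ be distinct. By theorem
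\ref{Boundary}, it suffices to separate them by the limit set of a
quasiconvex subgroup $L$ that contains no non-trivial power of an
element of $\cC$.

Take a geodesic ray from $p$ to $\xi$. A hyperplane that accumulates at
$\xi$ stays uniformly close to a tail of the ray, so there are only
finitely many such hyperplanes. We can therefore choose a hyperplane $W$
that crosses the ray and does not accumulate at $\xi$, such that the
half-space $W^+$ not containing $p$ satisfies
\begin{equation}\label{Deep}
d(p,W^+)>D+\limsup_{x\to\xi,\ y\to\eta}(x|y)_p.
\end{equation}
Apply lemma \ref{Sparse} with $R\geq\max\{4D,d(p,W^+)\}$.

Let $\Pi$ be the convex set of vertices that are not separated from $p$
by any member of $\cV$. All base-points $o\in\Pi$ determine the same
half-spaces and the same chains. Let $C$ be the union of the half-spaces
that can be joined to $W^+$ by a chain. Let $F$ be the set of vertices
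outside $C$ that are adjacent to $C$.

We have $F\subset\Pi$. Indeed, suppose that an edge leaves $C$ and ends
in one of our half-spaces. That half-space is disjoint from $C$, so the
edge passes from one of our half-spaces into a disjoint one. These two
are then complementary, although neither contains $p$.

Let $L=\{g\in K\mid g\Pi=\Pi,\ gC=C\}$. If $g\in K$ carries one edge
directed from $F$ to $C$ to another, then $g$ preserves $\Pi$, permutes
the chains, and so preserves $C$. Hence $L$ acts cocompactly on $F$.
Next, let $o$ lie on a geodesic between two points of $F$. Then
$o\in\Pi$, and neighbours $x,y\in C$ of the two points satisfy
$(x|y)_o\leq2$. Lemma \ref{Chains} gives $d(o,C)\leq D+2$, so
$d(o,F)\leq D+2$. Therefore $F$ and $L$ are quasiconvex, and the limit set
of $L$ is $\partial F$.

The vertices close to a given point of $\partial E\smallsetminus\partial F$
are joined to one another by geodesics that miss $F$. So they all lie in
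$C$ or all lie outside $C$. This divides
$\partial E\smallsetminus\partial F$ into two $L$-invariant open sets.
All vertices close to $\xi$ lie in $W^+$, so $\xi$ belongs to the first.
By condition 2 of lemma \ref{Sparse} and lemma \ref{Chains}, any
$x,y\in C$ satisfy $(x|y)_p\geq d(p,W^+)-D$. By (\ref{Deep}), $C$ does not
accumulate at $\eta$, so $\eta$ belongs to the second.

Finally, $Lp\subset\Pi$. By condition 3, $L$ contains no non-trivial
power of an element of $\cC$.
\end{pfof}

\section{Making subgroups of finite index}\label{Relators}

Throughout this section, $G$ is hyperbolic and $\cP$ is a finite almost
malnormal family of quasiconvex subgroups.

\subsection{A malnormal free subgroup}

The words in the next lemma are of a kind familiar from \cite{Ol93} and
\cite{Os10}.

\begin{lem}\label{Malnormal}
Let $L_1,\ldots,L_r$ be suitable subgroups, not necessarily distinct,
and let $t_1,\ldots,t_r\in G$. There are elements $b_j\in L_jt_jL_j$ that
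freely generate a quasiconvex subgroup $J$ such that $\cP\cup\{J\}$ is
almost malnormal.
\end{lem}
\begin{pf}
By lemma \ref{Suitable}, choose $e_j,f_j,g_j\in L_j$, pairwise
non-commensurable, so that the $3r$ cyclic subgroups they generate form
an almost malnormal family together with $\cP$. Call the left cosets of
these cyclic subgroups \emph{lines}. For large $k$, set
$$
b_j=f_j^k\,t_j\,g_j^k\,e_j^k.
$$
A reduced word in the $b_j$ spells a path made of long \emph{segments}
of lines, joined by connectors of bounded length. Consecutive segments
are labelled by non-commensurable elements. By the local-to-global
principle these paths are quasi-geodesics, with constants independent
of $k$. So $J$ is free on the $b_j$ and quasiconvex.

Suppose that a non-trivial element of $J$ is conjugate into some
$P\in\cP$. Then one of these paths is bi-infinite and lies within a
distance independent of $k$ of a coset of $P$. For large $k$, this
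contradicts the bounded overlap of that coset with a line.

Now suppose that $J\cap aJa^{-1}\neq1$. Then two bi-infinite paths
$\alpha$ and $\alpha'$, spelled from the vertices of $J$ and of $aJ$, have
the same end-points. They lie within a distance $\epsilon$ of each other
that is independent of $k$. Pick an occurrence of some $b_j^{\pm1}$ in
$\alpha$. Its connector joins a point $u\in Jf_j^k$ to $ut_j$, and the
adjacent segments lie in the lines $u\langle f_j\rangle$ and
$ut_j\langle g_j\rangle$.

Consider the parts of these two segments that lie within $\theta$ of the
connector, where $\theta$ is large compared with the overlap bounds and
$k$ is large compared with $\theta$. They stay close to a subpath of
$\alpha'$ that meets at most two consecutive segments. By bounded
overlap, those two segments lie in $u\langle f_j\rangle$ and
$ut_j\langle g_j\rangle$. Segments labelled by $f_j$ and $g_j$ are
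adjacent only inside an occurrence of $b_j^{\pm1}$. Hence there is
$u'\in aJf_j^k$ with $u'\langle f_j\rangle=u\langle f_j\rangle$ and
$u't_j\langle g_j\rangle=ut_j\langle g_j\rangle$. It follows that
$u^{-1}u'\in\langle f_j\rangle\cap t_j\langle g_j\rangle t_j^{-1}=1$, and
so $a\in J$.
\end{pf}

\subsection{The relators}

\begin{prop}\label{Finite index}
Suppose that $G$ is virtually special. Let $H_1,\ldots,H_m$ be suitable,
with $m\geq1$, let $B\subset G$ be finite, and let $K\lhd G$ be
torsion-free and of finite index. There is an epimorphism
$\pi:G\to\bar G$ such that:
\begin{enumerate}
\item $\bar G$ is non-elementary, virtually special and hyperbolic, with
trivial finite radical;
\item $\pi(K)\subset\pi(H_i)$ for every $i$;
\item $\pi$ is injective on $B$ and on each member of $\cP$, and
$\pi(\cP)$ is an almost malnormal family of quasiconvex subgroups of
infinite index;
\item if $G$ is torsion-free, then so is $\bar G$.
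\end{enumerate}
\end{prop}
\begin{pf}
Let $\nu=(i,s)$ range over the pairs in which $1\leq i\leq m$ and $s$
belongs to a fixed finite generating set of $K$. Lemmas \ref{Suitable}
and \ref{Malnormal} give a free subgroup $J\subset K$, as in the latter,
with a basis consisting of elements
$$
x_\nu,y_\nu\in H_i\cap K,\qquad a_\nu\in(H_i\cap K)\,s\,(H_i\cap K).
$$
For large $n$, put
$$
r_\nu=a_\nu\,x_\nu^{n+1}y_\nu\,x_\nu^{n+2}y_\nu\cdots x_\nu^{2n}y_\nu,
$$
and let $\bar G$ be the quotient of $G$ by the normal closure of the
$r_\nu$. Then $\pi(a_\nu)\in\pi(H_i)$, so $\pi(s)\in\pi(H_i)$, which
proves 2.

Each $r_\nu$ has length at least $n^2$ in $J$. Any subword of length
$5n$ of the periodic word $r_\nu^\infty$ contains a whole block of
$x_\nu$'s together with the letter on each side, and the length of this
block determines its position. So, in the Cayley tree $T$ of $J$,
distinct translates of the axes of the $r_\nu$ share fewer than $5n$
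edges. By classical small cancellation, the normal closure $N$ of the
$r_\nu$ in $J$ avoids any given finite subset of $J\smallsetminus1$ once
$n$ is large. The quotient $J/N$ is free on the $x_\nu$ and $y_\nu$.

Theorem \ref{Filling} now gives 4 and the injectivity in 3, and shows
that $\bar G$ is hyperbolic relative to $\pi(\cP)\cup\{J/N\}$. These
subgroups are hyperbolic, so $\bar G$ is hyperbolic and they form an
almost malnormal quasiconvex family. Since $J/N$ is free and
non-abelian, $\bar G$ is non-elementary and the rest of 3 follows. A
finite normal subgroup of $\bar G$ centralizes a finite-index subgroup of
$J/N$. It therefore lies in $J/N$, and is trivial.

It remains to prove that $\bar G$ is virtually special. By theorem
\ref{Recubulate}, $G$ acts geometrically on a CAT(0) cube complex $E$ in
which no non-trivial power of any $x_\nu$ preserves a hyperplane.
Subdivide to remove inversions, and fix a vertex $v$. The complex $E$
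does not depend on $n$, and below `bounded' means bounded independently
of $n$.

Let $\tilde Y_\nu$ be the convex hull of a combinatorial axis of $r_\nu$.
It lies in a bounded neighbourhood of that axis \cite{Ha08,SW}, and so in
a bounded neighbourhood of the image of the axis of $r_\nu$ in $T$ under
the orbit map. The complex $Y_\nu=\langle r_\nu\rangle\backslash\tilde Y_\nu$
is compact and deformation retracts to a closed geodesic. Its systole is
at least a fixed multiple of $n^2$.

Consider $g\tilde Y_\nu\cap g'\tilde Y_\mu$, where $g,g'\in G$ and either
$\nu\neq\mu$ or $g\langle r_\nu\rangle\neq g'\langle r_\nu\rangle$. If
$gJ\neq g'J$, its diameter is bounded, because these cosets have bounded
overlap. If $gJ=g'J$, its diameter is $O(n)$, by the estimate in $T$.

We claim that the carrier of any hyperplane $U$ also intersects
$\tilde Y_\nu$ in a set of diameter $O(n)$. Otherwise, by convexity, the
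carrier stays within bounded distance of the image of a subpath of
length $5n$ of the axis in $T$. This subpath contains vertices
$u,ux_\nu,\ldots,ux_\nu^n$. The hyperplanes $x_\nu^{-k}u^{-1}U$, for
$0\leq k\leq n$, then all meet a bounded ball about $v$. For large $n$ two
of them coincide, contrary to the choice of $E$.

For large $n$, then, the hyperplane carriers of $Y_\nu$ are embedded and
have diameter $O(n)$. Each hyperplane $U$ of $\tilde Y_\nu$ crosses the
axis once, and its $\langle r_\nu\rangle$-translates are disjoint. The
complement of its image in $Y_\nu$ is thus homeomorphic to the convex
region between $U$ and $r_\nu U$, and is contractible.

Since $K$ is torsion-free, $X=K\backslash E$ is a compact non-positively
curved cube complex. For each $\nu$, and each $g$ in a set of coset
representatives for $K$ in $G$, we have a local isometry
$\langle gr_\nu g^{-1}\rangle\backslash g\tilde Y_\nu\to X$. The normal
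closure in $K$ of the elements $gr_\nu g^{-1}$ is $\ker\pi$. For large
$n$, the estimates above verify the hypotheses of theorem
\ref{Cubulation}. So $\pi(K)$ acts geometrically on a CAT(0) cube
complex, and theorem \ref{Special} applies.
\end{pf}

\section{Regluing pre-covers}\label{Regluing}

If $G$ is torsion-free, we can take $K=G$ in proposition
\ref{Finite index}. In general we need the following.

\begin{prop}\label{Independent}
Let $G$ be a non-elementary virtually special hyperbolic group with
trivial finite radical, and let $G_0$ be a finite-index subgroup. There
is a torsion-free finite-index normal subgroup $K$ with $G_0K=G$.
\end{prop}

We will arrange that $G/K$ is a large alternating group. The combination
of pre-covers with Jordan's theorem was used for free groups by Wilton
\cite{Wil12}, and for right-angled Coxeter groups by Buran \cite{Bu}. Our
handles are modelled on those in Higman's coset diagrams (see \cite{Co}
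and \cite{Ev}).

By theorem \ref{Recubulate}, $G$ acts geometrically and without
inversions on a CAT(0) cube complex $E$, and we may assume that some
element of infinite order has no non-trivial power that preserves a
hyperplane. Let $W$ be a hyperplane that crosses its axis. Then
$\partial E\smallsetminus\partial W$ is the disjoint union of two
non-empty open sets $U_+$ and $U_-$, one on each side of $W$. The
stabilizer $G_W$ is quasiconvex and has infinite index. Co-orient the
translates of $W$ equivariantly, and fix a vertex $v$ adjacent to $W$ on
the negative side.

\subsection{Handles}

\begin{defn}
A subset $S$ of a $G$-set is a \emph{system of handles} if $G_W$ fixes $S$
pointwise, and $gS\cap S=\varnothing$ whenever $gW$ crosses $W$. An edge
of $E$ \emph{crosses $s\in S$ on the sheet $x$} if it is dual to a
hyperplane $gW$ with $gs=x$.
\end{defn}

The elements $g$ for which $gW$ crosses $W$ form finitely many double
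cosets of $G_W$. So, for a finite set $S$ of fixed points of $G_W$, being
a system of handles amounts to finitely many inequalities between
points.

If $G$ is torsion-free, a $G$-set is a cover of $G\backslash E$, and
handles are disjoint embedded elevations of $G_W\backslash W$ of degree
one. Cutting along them leaves a pre-cover whose hanging elevations all
have the same degree. By Stallings' Principle \cite{Wil07}, any matching
of these completes it to a cover. Here is a formula for the result that
remains valid in the presence of torsion.

Let $t$ be a permutation supported on $S$. For an oriented edge $e$, put
$\tau(e)=gt^{\pm1}g^{-1}$ if $e$ crosses $gW$, with the sign of the
crossing, and put $\tau(e)=1$ if $e$ crosses no translate of $W$. This is
well defined because $t$ commutes with $G_W$. For a path
$\alpha=e_1\cdots e_k$, put $\tau(\alpha)=\tau(e_1)\cdots\tau(e_k)$.

\begin{lem}\label{Reglue}
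The permutation $\tau(\alpha)$ depends only on the end-points of
$\alpha$. Writing $\tau(v,gv)$ for its value on a path from $v$ to $gv$,
the formula
$$
g*x=\tau(v,gv)\,gx
$$
defines an action of $G$. If some path from $v$ to $gv$ crosses no handle
on the sheet $gx$, then $g*x=gx$.
\end{lem}
\begin{pf}
Crossing hyperplanes contribute permutations with disjoint supports, so
$\tau$ is trivial on the boundary of every square. As $E$ is simply
connected, the first assertion follows. Since
$\tau(g\alpha)=g\tau(\alpha)g^{-1}$, we have
$$
\tau(v,gv)\,g\,\tau(v,hv)\,h=\tau(v,gv)\,\tau(gv,ghv)\,gh=\tau(v,ghv)\,gh.
$$
For the last assertion, note that every factor $\tau(e)$ fixes $gx$.
\end{pf}

\subsection{Primitive covers}

Call a $G$-set \emph{tame} if it has finitely many orbits, and its point
stabilizers are quasiconvex and of infinite index. The next lemma is a
ping-pong argument of the kind used to construct highly transitive
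actions (compare \cite{HO}).

\begin{lem}\label{Attach}
Let $X$ be tame, let $F\subset X$ be finite, and let $(p_1,\ldots,p_m)$
and $(q_1,\ldots,q_m)$ each be a tuple of distinct points. There is a
dense open set $O\subset\partial G\times\partial G$ with the following
property. Suppose that $(u^+,u^-)\in O$ and $n$ is large. Then the largest
quotient $X'$ of $X$ in which $u^np_i=q_i$ for all $i$ is tame, and $F$
injects into it. If $X=G/Q$, $m=1$ and $p_1=q_1=Q$, then
$X'=G/(Q*\langle u^n\rangle)$.
\end{lem}
\begin{pf}
Enlarge $F$ so that it contains the $p_i$ and $q_i$, and also a further
point in every orbit. The set $T=\{g\mid gF\cap F\neq\varnothing\}$ is
symmetric, and is a finite union of cosets of point stabilizers. Its set
$\Lambda$ of accumulation points in $\partial G$ is therefore closed and
nowhere dense. Let $O$ consist of the pairs of distinct points
$\xi,\eta\notin\Lambda$ such that
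$g\{\xi,\eta\}\cap\{\xi,\eta\}=\varnothing$ for all
$g\in T\smallsetminus1$.

Since $G$ is a convergence group, only finitely many $g\in T$ can violate
this condition near a given pair outside $\Lambda$. The graph of each $g$
is nowhere dense. So is the fixed set of $g\neq1$: it is the limit set of
the centralizer of $g$, which is quasiconvex and, as the finite radical
is trivial, of infinite index. Hence $O$ is open and dense.

Call a word $g_0u^{n_1}g_1\cdots u^{n_k}g_k$ \emph{admissible} if all
$g_j\in T$, all $|n_j|\geq n$, and $g_j\neq1$ whenever $0<j<k$ and
$n_jn_{j+1}<0$. Spell each $g_j$ by a geodesic. The subwords
$u^ag_ju^{a'}$ then spell uniform quasi-geodesics. For long $g_j$, this is
because $u^\pm\notin\Lambda$ bounds the Gromov products at the two
corners. For each of the finitely many short $g_j$, it is because the
corresponding bi-infinite path has distinct end-points. So, for large
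$n$, admissible words spell uniform quasi-geodesics, and those with
$k\geq1$ represent non-trivial elements. This gives the last assertion.

Suppose that $x,y\in F$ and $gx=y$ in $X'$. Then $g$ is a product that
carries $x$ to $y$ through points of $F$. Each factor is either an element
of $T$ acting as in $X$, or $u^n$ taking $p_i$ to $q_i$, or $u^{-n}$ taking
$q_i$ to $p_i$. A product of this kind with $k$ minimal is admissible,
because the tuples consist of distinct points. Taking $g=1$ shows that
$F$ injects into $X'$.

Now take $x=y$, and let $Q'$ be the stabilizer of $y$ in $X'$. Every corner
of the path spelled by the product lies in one of the finitely many
cosets $\{g\mid gx'=y\}$ of $Q'$, where $x'\in F$. The stabilizers in $X$
are quasiconvex, so the whole path lies in a bounded neighbourhood of
$Q'$. Thus $Q'$ is quasiconvex. If $y$ is none of the $p_i$ or $q_i$, then
$g_k\neq1$ whenever $k\geq1$. If $u^a\in Q'$ for some $a\geq n$, its
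expression followed by $u^{-a}$ would be an admissible word for the
identity. So $Q'$ has infinite index.
\end{pf}

The proof of the following lemma uses an idea of Margulis and Soifer
\cite{MSo}.

\begin{lem}\label{Primitive}
If $X$ is tame and $F\subset X$ is finite, there is an equivariant map
from $X$ to a finite primitive $G$-set that is injective on $F$.
\end{lem}
\begin{pf}
Applying lemma \ref{Attach} with $m=1$ to points in different orbits, we
may assume that $X=G/Q$. There is a finite non-empty set
$B\subset G\smallsetminus Q$ such that $F$ injects into $G/M$ whenever
$M\supset Q$ misses $B$. Given $b\in B$ and a generator $s\notin Q$ of $G$,
apply lemma \ref{Attach} to the pairs $(Q,bQ)$ and $(Q,sQ)$. The new
stabilizer $Q'$ can be taken to miss $B$, and it contains $u^n$ and
$s^{-1}u^nb$. So $s\in\langle Q',b\rangle$.

After finitely many such steps, we have $\langle Q,b\rangle=G$ for every
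$b\in B$. As $Q$ is proper and separable, it lies in a maximal subgroup
$M$ of finite index. Since $M\neq G$, it misses $B$.
\end{pf}

\begin{lem}\label{Core}
There are a finite primitive $G$-set $Y$, a system of two handles
$\{x_1,x_2\}\subset Y$, an element $\gamma\in G$ and a path $\alpha$ from
$v$ to $\gamma v$ such that:
\begin{enumerate}
\item $\gamma x_i=x_i$, and on the sheet $x_i$ the path $\alpha$ crosses
$x_i$ once, positively, and does not cross the other handle;
\item for any vertex $w$ and any $y,y'\in Y$, there are $g\in G$ with
$gy'=y$ and a path from $w$ to $gv$ that crosses no handle on the sheet
$y$;
\item every non-trivial element of finite order acts non-trivially on
$Y$.
\end{enumerate}
\end{lem}
\begin{pf}
Apply lemma \ref{Attach} to $G/G_W$, with $p_1=q_1$ the base coset and
$u^\pm\in U_\pm$. We obtain a tame $G$-set $G/Q$, where
$Q=G_W*\langle u^n\rangle$, in which the base coset $x$ is a handle. The
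$Q$-translates of $W$ are disjoint, so they are dual to a tree. The group
$Q$ acts on this tree with one orbit of edges and edge stabilizer $G_W$.
For large $n$, the hyperplanes $u^{nj}W$ with $0<j<k$ separate $v$ from
$u^{nk}v$, so no vertex of the tree is fixed.

Suppose that there are two orbits of vertices, so that
$Q=A*_{G_W}A'$. By the Kurosh theorem, $A=G_W*C$ and $A'=G_W*C'$. Killing
$G_W$ gives $\Z\cong C*C'$, so $C$ or $C'$ is trivial and $Q$ fixes a
vertex, a contradiction. Hence some $\gamma\in Q$ carries the
complementary region containing $v$ to the region on the other side of
$W$. Let $\alpha$ be a path from $v$ to $\gamma v$ that crosses $W$ once
and crosses no other $Q$-translate of $W$.

Now apply lemma \ref{Primitive} to $G/Q\sqcup G/Q\sqcup G/1$, and let
$x_1,x_2$ be the images of the two copies of $x$. That they form a system
of handles satisfying 1 amounts to finitely many inequalities, which we
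preserve. There are finitely many conjugacy classes of elements of
finite order, so 3 can be ensured using the orbit $G/1$.

For 2, consider the equivalence relation on pairs $(w,y)$ that is
generated by the diagonal action of $G$ and by moving $w$ along an edge
that crosses no handle on the sheet $y$. Two pairs are equivalent exactly
when they differ by a path of such edges followed by a translation. We
must therefore show that there is only one class.

Since $E$ is connected and $Y$ is transitive, it suffices to show that
$(w,x_i)$ and $(w',x_i)$ are equivalent whenever $ww'$ is dual to $W$. An
edge dual to a hyperplane that crosses $W$ crosses no handle on the sheet
$x_i$. So, on this sheet, all the vertices on a given side of the carrier
of $W$ are equivalent. The two sides are equivalent to each other by 1,
since $(\gamma v,x_i)$ is a translate of $(v,x_i)$.
\end{pf}

\subsection{An alternating quotient}

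\begin{pfof}{proposition \ref{Independent}}
Take $Y$ as in lemma \ref{Core}, and let $N$ be the kernel of the action
on $Y$. Let $\theta(g,y)$ be the signed number of times that a path from
$v$ to $gv$ crosses $x_1$ on the sheet $gy$. Then
$\theta(gh,y)=\theta(g,hy)+\theta(h,y)$. So each $\theta_y=\theta(\cdot,y)$
is a homomorphism $N\to\Z$, and conjugation by $G$ permutes these
homomorphisms.

On a non-trivial power of $\gamma$ that lies in $N$, the homomorphism
$\theta_{x_1}$ is non-zero and $\theta_{x_2}$ is zero. Thus every
$\theta_y$ is non-zero and, by primitivity, their kernels are pairwise
distinct. Non-zero homomorphisms to $\Z$ with nested kernels have equal
kernels. So for every $y\neq x_1$ there is $g_y\in N$ with
$$
\theta_{x_1}(g_y)=0\neq\theta_y(g_y).
$$

The normal subgroup $N_1=\bigcap_y\ker\theta_y$ is infinite, because
$G/N_1$ is virtually abelian. Start with $Q=1$ and, for each generator
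$s$ of $G$ in turn, apply lemma \ref{Attach} with $p_1=Q$, $q_1=sQ$ and
$u\in N_1$. This gives a quasiconvex subgroup $Q$ of infinite index with
$QN_1=G$. Apply lemma \ref{Primitive} to $G/Q\sqcup G/G_W$. We obtain a
finite transitive $G$-set $Z$ with a handle and a $Q$-fixed point $z$. We
can arrange that chosen paths from $v$ to $qv$, for $q$ in a finite
generating set of $Q$, do not cross the handle on the sheet $z$.

Let $k$ be a large prime, and set
$$
\Omega=(Y\times\Z/k)\sqcup Z_1\sqcup Z_2\sqcup Z_3,
$$
where $G$ acts trivially on $\Z/k$, the sets $Z_1$ and $Z_2$ are copies of
$Z$, and $Z_3$ is a copy of $Y$. Let $z_i\in Z_i$ be a handle, namely the
one just found if $i\leq2$, and regard $z$ as a point of $Z_1$. The points
$z_i$ and the points of $\{x_1,x_2\}\times\Z/k$ form a system of handles.
Let $t$ be the product of the $k$-cycle $(x_1,l)\mapsto(x_1,l+1)$ and the
three 3-cycles $\bigl(z_i,(x_2,2i-1),(x_2,2i)\bigr)$. From now on, $G$ acts
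on $\Omega$ as in lemma \ref{Reglue}. The original action and $t$ are both
even, so the new action is even.

The subgroup $Q$ fixes $z$, and $\gamma$ acts on $\{x_1\}\times\Z/k$ as a
$k$-cycle. Each edge of a path changes the second coordinate by at most
one, unless a 3-cycle is involved. Hence
\begin{equation}\label{Far}
g*(y,l)=(gy,\,l+\theta(g,y))
\end{equation}
whenever the distance from $l$ to $\{1,\ldots,6\}$ exceeds $d(v,gv)$. In
particular, the size of the support of each element of $N_1$ is bounded
independently of $k$.

The action is transitive. Indeed, $\gamma$ and part 2 of lemma \ref{Core}
show that $Y\times\Z/k$ lies in one orbit. Given $\omega\in Z_i$, take a
path $\beta$ from $v$ whose last edge, and no other, crosses $z_i$ on the
sheet $\omega$. Then $\tau(\beta)^{-1}\omega\in Y\times\Z/k$. By part 2 of
lemma \ref{Core}, we can continue $\beta$ to a vertex $gv$ without crossing
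a handle on this new sheet. So $g^{-1}*\omega\in Y\times\Z/k$.

Write each generator of $G$ as $qn$ with $q\in Q$ and $n\in N_1$. Let $c$
be a bound, independent of $k$, on the supports of these finitely many
elements $n$. Consider a block system with more than one block. One of
the elements $n$ must move the block containing $z$, so the blocks have
at most $c$ points. Taking the blocks to be singletons, we also see that
some element acts non-trivially with support of size at most $c$.

Formula (\ref{Far}) holds for all the elements $g_y^j$, with
$0\leq j\leq c$, outside a subset of $\Omega$ of bounded size. For large
$k$, therefore, some block $\Delta$ avoids this subset and contains a
point $(x_1,l)$. Suppose that $\Delta$ also contains $(y,l')$ with
$y\neq x_1$. The elements $g_y^j$ fix $(x_1,l)$, so they preserve $\Delta$,
and they carry $(y,l')$ to $c+1$ distinct points. This is impossible.
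Hence $\Delta\subset\{x_1\}\times\Z/k$. On this set $\gamma$ acts as a cycle
of prime length $k>c$, so $\Delta$ is a singleton.

The action is thus primitive. By Jordan's theorem, a primitive group
containing a non-trivial element of support at most $c$ contains the
alternating group, once the degree is large in terms of $c$
\cite[Theorem 3.3D]{DM}. So, for large $k$, the image of $G$ is
$\mathrm{Alt}(\Omega)$. Let $K$ be the kernel. By part 3 of lemma
\ref{Core} and formula (\ref{Far}), applied to representatives of the
conjugacy classes of finite order, $K$ is torsion-free. For large $k$ the
group $\mathrm{Alt}(\Omega)$ has no proper subgroup of index at most
$[G:G_0]$, and so $G_0K=G$.
\end{pfof}

\section{Common quotients and monsters}\label{End}

\begin{thm}\label{Main}
Let $G$ be a virtually special hyperbolic group, and let $\cP$ be a finite
almost malnormal family of quasiconvex subgroups. Let $H_1,\ldots,H_m$ be
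suitable, with $m\geq1$, and let $B\subset G$ be finite. There is an
epimorphism $\pi:G\to\bar G$ such that:
\begin{enumerate}
\item $\bar G$ is non-elementary, virtually special and hyperbolic;
\item $\pi(H_i)=\bar G$ for every $i$;
\item $\pi$ is injective on $B$ and on each member of $\cP$, and
$\pi(\cP)$ is an almost malnormal family of quasiconvex subgroups;
\item if $G$ is torsion-free, then so is $\bar G$.
\end{enumerate}
\end{thm}
\begin{pf}
Apply proposition \ref{Finite index} with any torsion-free finite-index
normal subgroup. This reduces us to the case in which $G$ has trivial
finite radical, the $H_i$ have finite index, and the members of $\cP$ have
infinite index. The $H_i$ are then still suitable. By proposition
\ref{Independent}, there is a torsion-free finite-index normal subgroup
$K$ with $(\bigcap_iH_i)K=G$. Apply proposition \ref{Finite index} again,
with this $K$. Then $\pi(H_i)=\pi(H_iK)=\bar G$.
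\end{pf}

\begin{cor}\label{Common}
Any non-elementary virtually special hyperbolic groups $G_1,\ldots,G_m$
have a common non-elementary virtually special hyperbolic quotient. It
can be chosen to contain any given virtually special hyperbolic group
$L$ as a quasiconvex subgroup.
\end{cor}
\begin{pf}
Each $G_i$ is virtually torsion-free, so shares a finite-index subgroup
with its quotient by its finite radical. We may therefore assume that
the finite radicals are trivial. The group $G=G_1*\cdots*G_m*L$ is
hyperbolic. It is virtually special, since it has a finite-index
subgroup that is a free product of special groups. With $\cP=\{L\}$, each
$G_i$ is suitable, because a finite subgroup normalized by $G_i$ lies in
$G_i$. Now apply theorem \ref{Main}.
\end{pf}

Recall that a group is \emph{locally embeddable into finite groups} if
every finite subset, with its partial multiplication, embeds in a finite
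group \cite{VG}. Such groups are sofic. The limiting construction below
follows Olshanskii \cite{Ol93}.

\begin{cor}\label{Monster}
There is a torsion-free Tarski monster $\Gamma$ that is locally embeddable
into finite groups. It can be chosen to be a quotient of every non-cyclic
torsion-free virtually special hyperbolic group.
\end{cor}
\begin{pf}
Enumerate the groups in the last sentence as $L_1,L_2,\ldots$. Enumerate
also the elements, and the pairs of elements, of the free group $\Gamma_0$
on $a$ and $b$. We construct epimorphisms $\Gamma_0\to\Gamma_1\to\cdots$ of
torsion-free virtually special hyperbolic groups. We also keep a finite
list $\cP$ of pairwise non-conjugate maximal cyclic subgroups, which is
initially empty. In a torsion-free hyperbolic group such a list is almost
malnormal, and every non-cyclic subgroup is suitable.

To pass from $\Gamma_{k-1}$ to $\Gamma_k$, do the following.
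\begin{enumerate}
\item Apply theorem \ref{Main} to the two factors of $\Gamma_{k-1}*L_k$.
\item If the $k$th pair of elements does not commute in the result, apply
theorem \ref{Main} to the subgroup that the pair generates.
\item If the $k$th element is non-trivial, add the maximal cyclic subgroup
containing it to $\cP$, unless a conjugate is already listed.
\end{enumerate}
In each application we use the current list $\cP$ and take
$B=\{1,[a,b]\}$. Part 3 of the theorem ensures that the members of $\cP$
remain maximal cyclic and pairwise non-conjugate.

Let $\Gamma$ be the direct limit. It is torsion-free and non-abelian, and
is a quotient of every $L_k$. Any two non-commuting elements generate
$\Gamma$, so its proper subgroups are abelian. Let $c\in\Gamma$ be
non-trivial. By step 3, from some stage onwards the maximal cyclic
subgroup containing a given lift of $c$ is generated by the image of one
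fixed element $z$. An element that conjugates $c$ to $c^{\pm1}$ in $\Gamma$
does so at some finite stage, and hence lies in $\langle z\rangle$.
Therefore every proper subgroup of $\Gamma$ is cyclic, and no non-trivial
cyclic subgroup is normal. So $\Gamma$ is a torsion-free Tarski monster.

Finally, a finite subset of $\Gamma$ lifts, with its partial
multiplication, to some $\Gamma_k$. This group is residually finite by
theorem \ref{Special}, so the subset embeds in a finite group.
\end{pf}

\end{document}
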